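\documentclass[11pt]{article}

\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{mydef}{Definition}[section]
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{prop}[mydef]{Proposition}
\newtheorem{cor}[mydef]{Corollary}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem{claim}[mydef]{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fD}{\mathfrak{D}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Gal}{Gal}
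\DeclareMathOperator{\rk}{rk}

\title{Quartic surfaces of prescribed height and Artin invariant\\ over prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that over every prime field $\F_p$ there is a smooth quartic surface of each height $1,\dots,10,\infty$. This was known for $p\le 7$, by computer search.
For odd $p$ we show that every Artin invariant $1\le\sigma\le 10$ is realized by a supersingular K3 surface over $\F_p$, and that the largest Picard number over $\F_p$ of such a surface is $23-2\sigma$.
For almost all $p$, the supersingular surfaces can also be chosen to be smooth quartics.
\end{abstract}

\tableofcontents

\section*{Introduction: K3 surfaces over prime fields}
\addcontentsline{toc}{section}{Introduction: K3 surfaces over prime fields}

The subject of this paper is the question which values of the two discrete invariants of a K3 surface in characteristic $p$, the height and the Artin invariant, occur over the field with $p$ elements.

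\subsection*{Elliptic curves and K3 surfaces}
\addcontentsline{toc}{subsection}{Elliptic curves and K3 surfaces}

Let us begin with the case of dimension one. The formal group of an elliptic curve has height $1$ or $2$, and by the work of Deuring \cite{Deuring} both values occur over $\F_p$ for every prime $p$.

For a K3 surface $X$, the role of this group is played by the formal Brauer group of Artin and Mazur \cite{AM}, whose height $h$ lies in $\{1,\dots,10,\infty\}$. If $h=\infty$, the surface is called supersingular. Its geometric N\'eron-Severi lattice then has rank $22$ and discriminant $-p^{2\sigma}$, where $1\le\sigma\le10$ is the Artin invariant \cite{Artin}.
For odd $p$ these invariants cut the moduli space of quartic K3 surfaces into twenty strata, of dimensions $19,18,\dots,0$. The cycle classes of the strata grow polynomially with $p$ (cf.\ \cite{EvdG}), so the Lang-Weil estimate does not produce $\F_p$-points on them, even when $p$ is large.

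\subsection*{The height}
\addcontentsline{toc}{subsection}{The height}

Taelman \cite{Taelman}, assuming a semistable reduction hypothesis, and Ito \cite{ItoL}, unconditionally for $p\ge5$, obtained K3 surfaces of every height over a finite extension of $\F_p$. Their constructions do not control the degree of this extension.

Over the prime field, the problem has been studied by computing with quartic surfaces. Quartics of all heights were found over $\F_2$ by Kedlaya and Sutherland \cite{KS}, over $\F_3$ by Kawakami, Takamatsu and Yoshikawa \cite{KTY}, and over $\F_5$ and $\F_7$ by Batubara, Garzella and Pan. We refer to the introduction of their paper \cite{BGP} for the question which heights occur over a given field, and for its history. Our first result answers this question for quartics in all remaining characteristics.

\begin{thm}[cf.\ Corollary \ref{allheights}]\label{introheight}
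For every prime $p$ and every $h\in\{1,\dots,10,\infty\}$ there is a smooth quartic surface in $\PP^3_{\F_p}$ of height $h$.
\end{thm}

By base change, the same holds over every field of characteristic $p$. We prove the theorem for $p\ge11$; for the four smaller primes it is the outcome of the computations just quoted.

As in \cite{Taelman} and \cite{ItoL}, the surfaces of finite height are reductions of complex K3 surfaces with complex multiplication. The point is to keep both the field of definition and the degree as small as possible. We write down an explicit CM field $E$ of degree $20$, depending on $p$ and $h$, which is unramified over its real subfield at all finite places. Following Gross and McMullen \cite{GM}, such a field carries an even unimodular lattice of signature $(2,18)$. A suitable sublattice of index three is the transcendental lattice of a quartic containing a line, and the main theorem of complex multiplication shows that the reduction of this quartic is projectively equivalent to its Frobenius conjugate.

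\subsection*{The Artin invariant}
\addcontentsline{toc}{subsection}{The Artin invariant}

Over $\bar\F_p$ all ten Artin invariants occur, as one sees from Ogus' theory of periods \cite{Ogus79}, \cite{Ogus83}. Less is known over the prime field. Sch\"utt \cite{Schuett} showed that the surface with $\sigma=1$ has a model over $\F_p$ of Picard number $21$ for every $p$. Delsarte surfaces realize further values of $\sigma$ for primes in certain congruence classes (cf.\ \cite{Goto}). Recently, Takamatsu and Yoshikawa \cite{TY} found a formula for the Artin invariant of a K3 hypersurface, and used it to exhibit equations for all ten values in characteristic $3$.

For a K3 surface $X_0$ over $\F_p$, we write $\rho(X_0)$ for the rank of $\Pic(X_0)$, the group of line bundles defined over $\F_p$.

\begin{thm}[cf.\ Theorem \ref{allartin} and Proposition \ref{bound}]\label{introartin}
Let $p$ be an odd prime and $1\le\sigma\le10$. There is a supersingular K3 surface $X_0$ over $\F_p$ of Artin invariant $\sigma$. Every such surface satisfies
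$$\rho(X_0)\le 23-2\sigma,$$
and equality is attained for all $p$ and $\sigma$.
\end{thm}

In our examples, Frobenius acts on the N\'eron-Severi lattice as a Coxeter element of a root lattice of rank $2\sigma-1$, whose form is multiplied by $-p$. The period of the surface is then found by Lang's theorem. To obtain a smooth quartic one needs in addition an invariant class of square $4$ whose orthogonal complement has no short vectors. We get it from Siegel's mass formula.

\begin{thm}[cf.\ Theorem \ref{artinquartic}]\label{introquartic}
For all but finitely many primes $p$ and every $1\le\sigma\le10$, there is a smooth supersingular quartic surface in $\PP^3_{\F_p}$ of Artin invariant $\sigma$.
\end{thm}

\begin{rem}
\begin{enumerate}[(i)]
\item By Theorems \ref{introheight} and \ref{introquartic}, for almost all $p$ each of the twenty strata contains a smooth quartic defined over $\F_p$.
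\item We do not treat $p=2$ in Theorem \ref{introartin}, and we do not determine the exceptional primes in Theorem \ref{introquartic}.
\end{enumerate}
\end{rem}

\section{Lattices and K3 surfaces}

We collect the facts on lattices and on projective models of K3 surfaces that will be used, and explain how to descend a polarized surface to the prime field. General references are \cite{Nikulin} and \cite{Huybrechts}.

Throughout the paper $k=\bar\F_p$, and $\varphi$ denotes the automorphism $a\mapsto a^p$ of $k$.

\subsection{Even lattices}

For an even lattice $L$ we denote by $A_L=L^\vee/L$ the discriminant group, by $q_L:A_L\to\Q/2\Z$ the discriminant form, and by $L(a)$ the lattice obtained by multiplying the form by $a$. A \emph{root} is a vector of square $-2$. Two even lattices lie in the same genus if and only if they have the same signature and isomorphic discriminant forms.

The Gauss sum of a finite quadratic form $q$ defines an additive invariant $\sign(q)\in\Z/8\Z$. Milgram's formula states that $\sign(q_L)=r-s$ if $L$ has signature $(r,s)$. For odd $p$ there are two nondegenerate forms on $\Z/p\Z$. Their invariants differ by $4$, and both are congruent to $p-1$ modulo $4$.

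\begin{prop}[\cite{Nikulin}, \S\S1.4--1.5, Corollaries 1.10.2 and 1.13.3]\label{nikulin}\textnormal{ }
\begin{enumerate}[(i)]
\item The even overlattices of $L\oplus M$ in which $L$ and $M$ are primitive correspond to the isotropic subgroups $H\subset A_L\oplus A_M$ meeting both summands trivially. The overlattice has index $|H|$ and discriminant form $H^\perp/H$. A pair of isometries of $L$ and $M$ extends to it if and only if it preserves $H$.
\item Let $q$ be a nondegenerate quadratic form on a finite cyclic group, and let $r,s\ge1$ satisfy $r+s\ge3$ and $r-s\equiv\sign(q)\bmod 8$. Then there is an even lattice of signature $(r,s)$ with discriminant form $q$, and it is unique up to isometry.
\end{enumerate}
\end{prop}

\subsection{Polarizations, heights and Artin invariants}\label{basics}

Let $X$ be a K3 surface over an algebraically closed field. For a root $\delta\in\NS(X)$, exactly one of $\pm\delta$ is effective. An effective class $\xi$ with $\xi^2>0$ is ample if and only if it is positive on all effective roots. Any class of positive square which is orthogonal to no root is carried to an ample class by an element of the group generated by $-1$ and the reflections in roots (cf.\ \cite{Huybrechts}, Chapter 8).

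\begin{prop}[\cite{SD}]\label{saintdonat}
Suppose that the characteristic is not $2$ or $3$, and let $\xi\in\NS(X)$ be a primitive ample class with $\xi^2\ge4$. If there is no $e\in\NS(X)$ with $e^2=0$ and $\langle e,\xi\rangle\in\{1,2\}$, then $\xi$ is very ample.
\end{prop}

A very ample class of square $4$ embeds $X$ as a smooth quartic in $\PP^3$.

Now let $X$ be a K3 surface over $k$, with $p$ odd. Its height is finite if and only if $H^2(X,W\cO_X)$ is a finitely generated $W(k)$-module \cite{AM}. It is infinite if and only if $\NS(X)$ has rank $22$ (\cite{Artin}, \cite{MP}). In that case $\NS(X)$ is a lattice of the following kind.

\begin{mydef}
A \emph{supersingular K3 lattice of Artin invariant $\sigma$} is an even lattice $N$ of signature $(1,21)$ with $A_N\cong(\Z/p\Z)^{2\sigma}$.
\end{mydef}

The height and the Artin invariant of a K3 surface over $\F_p$ are by definition those of its base change to $k$.

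\subsection{Descent to the prime field}

For a K3 surface $X$ over $k$ we put $X^\varphi=X\otimes_{k,\varphi}k$. Base change of line bundles gives an isometry $c:\NS(X)\to\NS(X^\varphi)$ which preserves ampleness. A model $X_0$ of $X$ over $\F_p$ determines an isomorphism $\iota:X\to X^\varphi$. The element $\varphi\in\Gal(k/\F_p)$ then acts on $\NS(X)$ by $\iota^*\circ c$. As $\F_p$ has trivial Brauer group, $\Pic(X_0)$ is the lattice of invariants.

\begin{prop}\label{descent}
Let $\xi\in\NS(X)$ be ample, and let $\iota:X\to X^\varphi$ be an isomorphism with $\iota^*c(\xi)=\xi$. Then $\iota$ comes from a model $X_0$ of $X$ over $\F_p$, and $\xi\in\Pic(X_0)$.
\end{prop}

\begin{proof}
Embed $X$ in $\PP^n_k$ by a complete linear system of a multiple of $\xi$. Then $X^\varphi$ is the subscheme $\varphi(X)$ obtained by applying $\varphi$ to the equations, and $\iota$ is the restriction of some $A\in\mathrm{PGL}_{n+1}(k)$. By Lang's theorem \cite{Lang} we can write $A=\varphi(B)^{-1}B$. We get $\varphi(BX)=\varphi(B)AX=BX$, so $BX$ is defined over $\F_p$. The isomorphism attached to this model is $\varphi(B)^{-1}B=A$.
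\end{proof}

\section{Periods of supersingular K3 surfaces}

In this section we recall the crystalline Torelli theorem, and we show that there are periods on which Frobenius acts through a prescribed isometry. Here and in Section \ref{sectionss} the prime $p$ is odd.

\subsection{The crystalline Torelli theorem}

Let $N$ be a supersingular K3 lattice of Artin invariant $\sigma$. The subspace
$$V=pN^\vee/pN\subset N/pN$$
is isomorphic to $A_N$ and carries the nondegenerate form $\frac1p\langle-,-\rangle\bmod p$. This form is \emph{non-split}: $V$ has no totally isotropic subspace of dimension $\sigma$ (\cite{RS}, \S1; \cite{Ogus79}, \S3). Equivalently, $\varphi=\mathrm{id}\otimes\varphi$ exchanges the two families of maximal isotropic subspaces of $V_k=V\otimes k$. Recall that two such subspaces which meet in codimension one lie in different families.

\begin{mydef}[\cite{Ogus79}, \S3]
A totally isotropic subspace $K\subset V_k$ of dimension $\sigma$ is \emph{strictly characteristic} if $K+\varphi(K)$ has dimension $\sigma+1$ and $\sum_{i\ge0}\varphi^i(K)=V_k$.
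\end{mydef}

Ogus shows in loc.\ cit.\ that for such a subspace
\begin{equation}\label{line}
\ell_K=K\cap\varphi(K)\cap\dots\cap\varphi^{\sigma-1}(K)
\end{equation}
is a line, and that the lines $\varphi^i(\ell_K)$ span $V_k$.

For a supersingular K3 surface $X$ over $k$, define $K_X$ by the condition that $\varphi(K_X)$ is the kernel of the Chern class map $\NS(X)\otimes k\to H^2_{dR}(X)$. It is a strictly characteristic subspace, the \emph{period} of $X$. De Rham cohomology commutes with base change, so that
\begin{equation}\label{conjperiod}
K_{X^\varphi}=c(\varphi(K_X)).
\end{equation}

\begin{thm}[\cite{Ogus83}; for $p=3$ see \cite{BL}, \S5.1]\label{torelli}\textnormal{ }
\begin{enumerate}[(i)]
\item For every supersingular K3 lattice $N$ and every strictly characteristic $K\subset V_k$, there are a K3 surface $X$ over $k$ and an isometry $N\cong\NS(X)$ taking $K$ to $K_X$.
\item Let $X,X'$ be supersingular K3 surfaces over $k$. An isometry $\NS(X')\to\NS(X)$ which takes $K_{X'}$ to $K_X$ and some ample class to an ample class is induced by an isomorphism $X\to X'$.
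\end{enumerate}
\end{thm}

\subsection{Periods with prescribed Frobenius}

\begin{prop}\label{period}
Let $g$ be an isometry of $V$ whose characteristic polynomial $\chi\in\F_p[x]$ is separable and divisible by $x^2-1$. Then there is a strictly characteristic subspace $K\subset V_k$ with $\varphi(K)=g(K)$.
\end{prop}

\begin{proof}
Let $\mathcal{Y}$ be the set of lines $[e]\subset V_k$ such that
\begin{equation}\label{orth}
\langle e,g^ie\rangle=0\quad\text{for all } |i|<\sigma .
\end{equation}
It is stable under $\varphi$ and under the centralizer of $g$ in the orthogonal group of $V$. Denote by $Z$ the identity component of this centralizer, a torus over $\F_p$.

\begin{claim}\label{twoorbits}
The set $\mathcal{Y}$ consists of two orbits of $Z(k)$, which are exchanged by $g$. For $[e]\in\mathcal{Y}$ the vectors $e,ge,\dots,g^{2\sigma-1}e$ form a basis of $V_k$.
\end{claim}

\begin{proof}[Proof of Claim]
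Choose eigenvectors $v_\zeta$, indexed by the roots $\zeta$ of $\chi$, with $\langle v_\zeta,v_{1/\zeta}\rangle=1$. For $e=\sum a_\zeta v_\zeta$ put $b_\zeta=a_\zeta a_{1/\zeta}$. Then $\langle e,g^ie\rangle=\sum b_\zeta\zeta^i$, so (\ref{orth}) is a Vandermonde system of rank $2\sigma-1$ in the $2\sigma$ unknowns $b_\zeta$. Since $\sum_\zeta\zeta^j/\chi'(\zeta)=0$ for $0\le j\le2\sigma-2$, its solutions are
\begin{equation}\label{bzeta}
b_\zeta=t\,\zeta^{\sigma-1}/\chi'(\zeta),\qquad t\in k.
\end{equation}
Here $t=\langle e,g^\sigma e\rangle$. We discard the lines with $t=0$: \emph{from now on, and in the statement of the Claim, $\mathcal{Y}$ denotes the set of lines satisfying (\ref{orth}) and $\langle e,g^\sigma e\rangle\neq0$.} This set has the same stability properties.

The polynomial $\chi$ is the product of $x^2-1$ and a palindromic polynomial, hence $\chi(x)=-x^{2\sigma}\chi(1/x)$. Differentiating gives $\chi'(\zeta)=\zeta^{2\sigma-2}\chi'(1/\zeta)$. The right hand side of (\ref{bzeta}) is therefore invariant under $\zeta\mapsto1/\zeta$, and the equations can be solved for the $a_\zeta$.

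Scale $e$ so that $t=1$; this determines $e$ up to sign. The coefficients $a_1$ and $a_{-1}$ are then each determined up to sign, and for every other pair $\{\zeta,1/\zeta\}$ only the product $a_\zeta a_{1/\zeta}$ is prescribed. The torus $Z$ fixes $a_{\pm1}$ and acts transitively on the remaining choices. Hence there are two orbits, distinguished by the two opposite values of $a_1/a_{-1}$, and $g$ exchanges them. All $a_\zeta$ are nonzero, so $e$ is a cyclic vector for $g$.
\end{proof}

For $[e]\in\mathcal{Y}$, the span $K(e)$ of $e,ge,\dots,g^{\sigma-1}e$ is a maximal isotropic subspace. As $Z$ is connected, the family of $K(e)$ only depends on the orbit of $[e]$. The subspaces $K(e)$ and $K(ge)$ meet in codimension one, so the two orbits give the two different families. Since $V$ is non-split, it follows that $\varphi$ exchanges the two orbits.

Thus $g^{-1}\varphi$ preserves each orbit. Pick $y_0\in\mathcal{Y}$ and write $g^{-1}\varphi(y_0)=z_0y_0$ with $z_0\in Z(k)$. By Lang's theorem there is $z\in Z(k)$ with $\varphi(z)z_0=z$, and then the line $[e]=zy_0$ satisfies $\varphi[e]=[ge]$. For $K=K(e)$ we obtain $\varphi^i(K)=g^i(K)$ for all $i$. By the Claim, $K$ is strictly characteristic.
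\end{proof}

\begin{cor}\label{realize}
Let $N$ be a supersingular K3 lattice, and $g$ an isometry of $N$ whose characteristic polynomial on $A_N$ is separable and divisible by $x^2-1$. Let $\xi\in N$ be a class of positive square which is fixed by $g$ and orthogonal to no root. Then there are a K3 surface $X_0$ over $\F_p$ and an isometry $\NS(X_{0,k})\cong N$ under which $\xi$ is ample and $\Pic(X_0)=N^g$.
\end{cor}

\begin{proof}
Choose $K$ as in Proposition \ref{period}, and a surface $X$ with period $K$ as in Theorem \ref{torelli}(i). Reflections in roots act trivially on $A_N$, and $-1$ preserves every subspace of $V_k$. We may therefore modify the marking $N\cong\NS(X)$ so that $\xi$ is ample, without changing $K$.

By (\ref{conjperiod}), the isometry $g^{-1}c^{-1}:\NS(X^\varphi)\to\NS(X)$ takes $K_{X^\varphi}$ to $g^{-1}\varphi(K)=K$. It takes the ample class $c(\xi)$ to $\xi$. By Theorem \ref{torelli}(ii) it is induced by an isomorphism $\iota:X\to X^\varphi$. Proposition \ref{descent} gives a model over $\F_p$ for which $\varphi$ acts on $N$ by $g^{-1}$.
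\end{proof}

\section{Supersingular K3 surfaces over prime fields}\label{sectionss}

We construct isometries to which Corollary \ref{realize} applies, and deduce Theorems \ref{introartin} and \ref{introquartic}.

\subsection{Coxeter elements}\label{coxeter}

Fix $1\le\sigma\le10$. We define a positive definite root lattice of rank $2\sigma-1$ by
$$R=\begin{cases}\mathsf{A}_1\oplus\mathsf{A}_{2\sigma-2}&\text{if }p\nmid2\sigma-1,\\ \mathsf{A}_{2\sigma-1}&\text{if }p\mid2\sigma-1,\end{cases}$$
where $\mathsf{A}_0=0$. The group $R^\vee/R$ is cyclic of order $n=2(2\sigma-1)$, respectively $n=2\sigma$. In both cases $p\nmid n$. Let $w$ be a Coxeter element of $R$. It acts trivially on $R^\vee/R$, and the product of its characteristic polynomial with $x-1$ is
\begin{equation}\label{charpoly}
(x+1)(x^{2\sigma-1}-1),\quad\text{respectively}\quad x^{2\sigma}-1.
\end{equation}
This polynomial is divisible by $x^2-1$ and separable modulo $p$.

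\begin{prop}\label{latticeN}
There is a supersingular K3 lattice $N$ of Artin invariant $\sigma$ with an isometry $g$ such that:
\begin{enumerate}[(i)]
\item the lattice $P=N^g$ has signature $(1,22-2\sigma)$, and $A_P$ is cyclic of order $np$;
\item the complement $P^\perp$ is $R(-p)$, and $P\oplus P^\perp$ has index $n$ in $N$;
\item the characteristic polynomial of $g$ on $A_N$ is (\ref{charpoly}).
\end{enumerate}
\end{prop}

\begin{proof}
The discriminant group of $R(-p)$ is
$$p^{-1}R^\vee/R=(R^\vee/R)\oplus(p^{-1}R/R).$$
Write $q_n\oplus q_p$ for the corresponding decomposition of the discriminant form. The form $q_p$ is an orthogonal sum of $2\sigma-1$ forms on $\Z/p\Z$, hence $\sign(q_p)\equiv p-1\bmod4$. Milgram's formula for $R(-p)$ gives
$$\sign(-q_n)=2\sigma-1+\sign(q_p).$$
For either nondegenerate form $q'$ on $\Z/p\Z$ we thus have
$$\sign(-q_n\oplus q')\equiv2\sigma-1+2(p-1)\equiv1-(22-2\sigma)\mod4.$$
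For one of the two choices of $q'$ the outer terms agree modulo $8$. By Proposition \ref{nikulin}(ii) there is an even lattice $P$ of signature $(1,22-2\sigma)$ with discriminant form $-q_n\oplus q'$.

Glue $P$ and $R(-p)$ along the subgroups of order $n$. The resulting even lattice $N$ has signature $(1,21)$ and discriminant group $\Z/p\Z\oplus p^{-1}R/R$. As $w$ is trivial on $R^\vee/R$, the isometry $\mathrm{id}_P\oplus w$ extends to an isometry $g$ of $N$. A Coxeter element has no nonzero fixed vector, so $N^g=P$. The remaining assertions are clear from the construction.
\end{proof}

\begin{thm}\label{allartin}
For every odd prime $p$ and every $1\le\sigma\le10$ there is a supersingular K3 surface $X_0$ over $\F_p$ of Artin invariant $\sigma$ with $\rho(X_0)=23-2\sigma$.
\end{thm}

\begin{proof}
Take $N$, $g$ and $P$ as in Proposition \ref{latticeN}. The lattice $P^\perp=R(-p)$ contains no root, so none of the hyperplanes $\delta^\perp$ defined by the roots $\delta\in N$ contains $P$. These hyperplanes are locally finite in the cone of vectors of positive square. Hence some $\xi\in P$ of positive square lies on none of them, and we apply Corollary \ref{realize}.
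\end{proof}

The Picard number of these surfaces is as large as possible.

\begin{prop}\label{bound}
If $X_0$ is a supersingular K3 surface over $\F_p$ of Artin invariant $\sigma$, then $\rho(X_0)\le23-2\sigma$.
\end{prop}

\begin{proof}
Let $X=X_{0,k}$ and $N=\NS(X)$, and let $g^{-1}$ be the action of $\varphi$ on $N$. By (\ref{conjperiod}) the period $K=K_X$ satisfies $\varphi(K)=g(K)$. As $g$ and $\varphi$ commute on $V_k$, the line (\ref{line}) satisfies $\varphi^i(\ell_K)=g^i(\ell_K)$ for all $i$. These lines span $V_k$. So $g$ has a cyclic vector, and $\dim V^g\le1$. The subspace $V$ has codimension $22-2\sigma$ in $N/pN$, hence $\dim(N/pN)^g\le23-2\sigma$. Finally $N^g$ is primitive in $N$, so $N^g/pN^g$ injects into $(N/pN)^g$.
\end{proof}

\subsection{Supersingular quartics}

To control the degree we need definite lattices without short vectors in a given genus. The averaging argument below is the one used by Conway and Thompson for unimodular lattices (cf.\ \cite{MH}, Chapter II, \S9).

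\begin{prop}\label{siegel}
Fix an even integer $r\ge2$ and positive integers $a$ and $B$. If the prime $p$ is large enough, then every genus of positive definite even lattices of rank $r$ and determinant $ap$ contains a lattice in which all nonzero vectors have square greater than $B$.
\end{prop}

\begin{proof}
Suppose first that $r=2$. After dividing by a bounded scalar, the genus becomes a genus of primitive binary quadratic forms whose discriminant $D<0$ is divisible by $p$ and has a bounded number of prime factors. By Gauss' genus theory, it contains a proportion of the classes of discriminant $D$ which is bounded from below. The class number tends to infinity with $|D|$ \cite{Heilbronn}. On the other hand, the number of reduced forms of discriminant $D$ with minimum at most $B$ is bounded in terms of $B$. This proves the assertion.

Let $r\ge4$ and $p>2aB$, and fix $1\le t\le B$. By Siegel's theorem \cite{Siegel}, the weighted mean over the genus of the number of vectors of square $t$ is
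$$\frac{\pi^{r/2}\,t^{r/2-1}}{\Gamma(r/2)\sqrt{ap}}\prod_\ell\delta_\ell,$$
where $\delta_\ell$ is the density of the representations of $t$ over $\Z_\ell$. For $\ell\nmid2atp$ we have $\delta_\ell=1\pm\ell^{-r/2}\le1+\ell^{-2}$. Modulo $p$ the equation $x^2=t$ has at most $2p^{r-1}$ solutions, all of them nonsingular, so $\delta_p\le2$. For each of the primes $\ell\mid2at$ there are only finitely many $\Z_\ell$-lattices of rank $r$ with determinant in $a\Z_\ell^\times$, so $\delta_\ell$ is bounded independently of $p$.

Summing over $t$, the mean number of nonzero vectors of square at most $B$ is $O(p^{-1/2})$. As soon as it is less than $1$, some lattice of the genus has no such vector.
\end{proof}

\begin{thm}\label{artinquartic}
For all sufficiently large primes $p$ and every $1\le\sigma\le10$ there is a smooth supersingular quartic $X_0\subset\PP^3_{\F_p}$ of Artin invariant $\sigma$ with $\rho(X_0)=23-2\sigma$.
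\end{thm}

\begin{proof}
Put $B=16\cdot38^2$ and assume $p>B$. Take $N$, $g$ and $P$ as in Proposition \ref{latticeN}. Since $p\nmid2\sigma-1$, we have $n=2(2\sigma-1)\le38$.

\begin{claim}
The lattice $P$ contains a vector $\xi$ with $\xi^2=4$.
\end{claim}

\begin{proof}[Proof of Claim]
By Proposition \ref{nikulin}(ii), the indefinite lattice $P$ is alone in its genus. It is thus enough to represent $4$ over every $\Z_\ell$. As $A_P$ is cyclic and $\rk P\ge3$, the lattice $P\otimes\Z_\ell$ has a unimodular orthogonal summand of rank at least two. For odd $\ell$ this summand represents all units. For $\ell=2$ we have $P\otimes\Z_2\cong M\oplus\langle2u\rangle$, with $u$ a unit and $M\ne0$ even and unimodular. Such a lattice $M$ contains one of the forms $2xy$ and $2(x^2+xy+y^2)$, so it represents every element of $2\Z_2^\times$, and in particular $4-2u$.
\end{proof}

Let $L$ be the orthogonal complement of $\xi$ in $P$. It is negative definite of rank $22-2\sigma$. The index of $\Z\xi\oplus L$ in $P$ divides $4$, so $\det L=ap$ with $a\le4n$.

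If $L'$ lies in the genus of $L$, it has the same discriminant form. By Proposition \ref{nikulin}(i) we can glue $L'$ to $\Z\xi$ so as to obtain a lattice with the signature and discriminant form of $P$, which is then isometric to $P$. In other words, every lattice in the genus of $L$ is the complement of a vector of square $4$ in $P$. Applying Proposition \ref{siegel} to $L(-1)$, we may assume for large $p$ that $|x^2|>B$ for all nonzero $x\in L$.

Now let $x\in N$ be nonzero and orthogonal to $\xi$. Then $nx\in L\oplus R(-p)$, so $n^2|x^2|>B$, and hence
\begin{equation}\label{noshort}
|x^2|>16.
\end{equation}
In particular $\xi$ is orthogonal to no root. Corollary \ref{realize} gives a K3 surface $X_0$ over $\F_p$ with geometric N\'eron-Severi lattice $N$ and $\Pic(X_0)=P$, on which $\xi$ is ample.

The class $\xi$ is primitive because $N$ is even. If $e\in N$ satisfied $e^2=0$ and $\langle e,\xi\rangle=j\in\{1,2\}$, then $4e-j\xi$ would be orthogonal to $\xi$ and of square $-4j^2$, contradicting (\ref{noshort}). By Proposition \ref{saintdonat}, the line bundle $\xi$ embeds $X_0$ as a quartic in $\PP^3_{\F_p}$.
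\end{proof}

\section{K3 surfaces with complex multiplication}

We now turn to finite heights. We recall the arithmetic of K3 surfaces with complex multiplication, and derive a condition under which the reduction of such a surface is defined over $\F_p$. References are \cite{Rizov}, \cite{Valloni} and \cite{ItoCM}.

\subsection{Reciprocity and reduction}

Let $X$ be a complex projective K3 surface, with transcendental lattice $T(X)\subset H^2(X,\Z(1))$. One says that $X$ has \emph{complex multiplication} by a CM field $E$ if $E$ is the endomorphism algebra of the Hodge structure $T(X)_\Q$ and $\dim_ET(X)_\Q=1$. We view $E$ as a subfield of $\bar\Q\subset\C$ through its action on $H^{2,0}(X)$.

For $\tau\in\mathrm{Aut}(\C)$, transport of structure in \'etale cohomology is an isometry
$$\tau_*:H^2(X,\hat\Z(1))\to H^2(X^\tau,\hat\Z(1)),$$
which maps $\NS(X)$ onto $\NS(X^\tau)$ and preserves ample classes. The main theorem of complex multiplication describes its transcendental part.

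\begin{thm}[\cite{Rizov}; see also \cite{Valloni}]\label{mainCM}
A K3 surface $X$ with complex multiplication by $E$ is defined over $\bar\Q$. Let $\tau\in\mathrm{Aut}(\C/E)$, and let $s\in\A_{E,f}^\times$ be an id\`ele which maps to $\tau|_{E^{ab}}$ under the reciprocity map. Then there is a Hodge isometry $\eta:T(X)_\Q\to T(X^\tau)_\Q$ such that
$$\tau_*=\eta\circ(s/\bar s)\quad\text{on }T(X)\otimes\A_f .$$
\end{thm}

We fix the sign of the reciprocity map so that this formula holds. The choice plays no role below.

Fix an embedding $\bar\Q\subset\bar\Q_p$. The theorem implies that the inertia group at $p$ of a field of definition containing $E$ acts on $H^2(X,\Q_\ell(1))$ through a finite quotient, for $\ell\neq p$. Indeed, for $\tau$ in this group we can take for $s$ a unit supported above $p$. Then $\eta\in E$ is a unit at all finite places and satisfies $\eta\bar\eta=1$, so it is a root of unity.

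\begin{thm}[\cite{Matsumoto}, Theorem 1.1]\label{goodred}
Let $X$ be a K3 surface over a finite extension of $\Q_p$, with a very ample line bundle $\xi$ such that $p>\xi^2+4$. If the second $\ell$-adic cohomology of $X$ is unramified for some $\ell\ne p$, then after a finite extension $X$ is the generic fiber of a smooth proper algebraic space over the ring of integers.
\end{thm}

\begin{thm}[\cite{ItoCM}, Theorem 1.1]\label{ito}
Let $X$ have complex multiplication by $E$ and potentially good reduction $\bar X$ over $k$ with respect to $\bar\Q\subset\bar\Q_p$. Let $\fp$ be the induced prime of $E$. If $\fp\ne\bar\fp$, then $\bar X$ has height $[E_\fp:\Q_p]$ and Picard number $22-[E:\Q]$.
\end{thm}

\subsection{Reductions defined over the prime field}\label{CMdescent}

Let $E$ be a CM field and $\fp\ne\bar\fp$ a prime of $E$ with residue field $\F_p$. Suppose that we are given $\gamma\in E$ with
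$$\gamma\bar\gamma=1,\qquad(\gamma)=\fp\,\bar\fp^{-1}.$$
We denote by $\gamma^{(p)}$ the finite id\`ele whose components are $1$ at $\fp$ and $\bar\fp$, and $\gamma$ at all other places. It is a unit at every place.

\begin{prop}\label{criterion}
Let $X$ be a K3 surface with complex multiplication by $E$, and $\xi$ a very ample class on $X$. Assume that
\begin{enumerate}[(i)]
\item $p>\xi^2+4$, and $p$ does not divide the discriminant of $\NS(X)$;
\item $\gamma^{(p)}$ preserves $T(X)\otimes\hat\Z$ and acts trivially on $A_{T(X)}$.
\end{enumerate}
Then there are a K3 surface $X_0$ over $\F_p$ of height $[E_\fp:\Q_p]$ and an isometry $\NS(X)\cong\NS(X_{0,k})$ which takes $\xi$ to an ample class in $\Pic(X_0)$.
\end{prop}

\begin{proof}
Choose $\bar\Q\subset\bar\Q_p$ inducing $\fp$. Let $s$ be the id\`ele with component $\gamma$ at $\fp$ and $1$ elsewhere, and let $\tau\in\Gal(\bar\Q_p/E_\fp)$ correspond to $\gamma$ under local reciprocity. As $\gamma$ is a uniformizer of $E_\fp$ and the residue field is $\F_p$, the automorphism $\tau$ induces $\varphi^{\pm1}$ on $k$. We also write $\tau$ for an extension of $\tau|_{\bar\Q}$ to $\C$.

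\begin{claim}\label{conjugate}
The polarized surfaces $(X,\xi)$ and $(X^\tau,\tau_*\xi)$ are isomorphic.
\end{claim}

\begin{proof}[Proof of Claim]
Since $\bar\gamma=\gamma^{-1}$, the id\`ele $s/\bar s$ has component $\gamma$ at $\fp$ and $\bar\fp$, and $1$ elsewhere. Hence $(s/\bar s)\cdot\gamma^{(p)}=\gamma$. By (ii), the isometry $\gamma^{(p)}$ and the identity of $\NS(X)$ extend to an isometry $\alpha$ of $H^2(X,\hat\Z(1))$. Consider
$$\tau_*\circ\alpha:H^2(X,\hat\Z(1))\overset{\sim}{\longrightarrow}H^2(X^\tau,\hat\Z(1)).$$
On $\NS(X)$ it agrees with $\tau_*$. On $T(X)$ it agrees with the rational Hodge isometry $\eta\circ\gamma$, by Theorem \ref{mainCM}. So it comes from a Hodge isometry $H^2(X,\Q)\to H^2(X^\tau,\Q)$, which is integral at every prime and takes $\xi$ to $\tau_*\xi$. The Claim follows from the global Torelli theorem.
\end{proof}

By Theorem \ref{goodred} and the observation preceding it, $X$ has a smooth proper model $\mathcal{X}$ over the ring of integers of a finite Galois extension of $\Q_p$. We take this extension so large that $\NS(X)$ and the isomorphism of Claim \ref{conjugate} are defined over it. By Theorem \ref{ito}, the geometric special fiber $\bar X$ has height $[E_\fp:\Q_p]$ and the same Picard number as $X$.

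The specialization map $\NS(X)\to\NS(\bar X)$ is an isometric embedding of finite index. Its cokernel has no $\ell$-torsion for $\ell\ne p$, because $\NS(X)\otimes\Z_\ell$ is primitive in $\ell$-adic cohomology. The square of the index divides the discriminant of $\NS(X)$, so by (i) the map is bijective. Effective classes specialize to effective classes. Hence $X$ and $\bar X$ have the same effective roots, and $\xi$ is ample on $\bar X$ by Section \ref{basics}.

Thus $\mathcal{X}$ and $\mathcal{X}^\tau$ are smooth projective polarized schemes with isomorphic polarized generic fibers. A K3 surface is not ruled, so by the theorem of Matsusaka and Mumford \cite{MM} the polarized special fibers are isomorphic as well. As $\tau$ induces $\varphi^{\pm1}$, this shows that $(\bar X,\xi)\cong(\bar X^\varphi,c(\xi))$. We conclude by Proposition \ref{descent}.
\end{proof}

\section{Quartic surfaces of prescribed height}

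In this section we construct the data required in Proposition \ref{criterion} and prove Theorem \ref{introheight}. We fix a prime $p\ge11$ and an integer $1\le h\le10$, and we set $m=10-h$.

\subsection{A CM field of degree twenty}

Let $C_j\in\Z[Y]$ be the Chebyshev polynomial with $C_j(x+x^{-1})=x^j+x^{-j}$. It satisfies $C_j(2\cos t)=2\cos jt$ and $C_j'(2)=j^2$. Put
$$A=\begin{cases}C_{10}-C_8&\text{if }p\equiv1\bmod3\text{ and }3\nmid m,\\ C_{10}-2&\text{otherwise,}\end{cases}$$
and define
$$\Psi=pA+2C_m+5.$$
This is a polynomial of degree $10$ with leading coefficient $p$. Note that
\begin{equation}\label{small}
1\le2C_m+5\le9\quad\text{on }[-2,2].
\end{equation}

\begin{prop}\label{polynomial}\textnormal{ }
\begin{enumerate}[(i)]
\item We have $\Psi(2)=9$ and $3\nmid\Psi'(2)$. If $m$ is odd, then $\Psi(-2)=1$. If $m$ is even, then $\Psi$ is an even polynomial.
\item All roots of $\Psi$ are real and lie in $(-2,2)$.
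\item The polynomial $\Psi$ is irreducible over $\Q$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The polynomial $A$ is even and vanishes at $\pm2$, which gives everything except the statement on the derivative. If $A=C_{10}-C_8$, then $\Psi'(2)=36p+2m^2\equiv2\bmod3$. Otherwise $\Psi'(2)=100p+2m^2$. This is congruent to $p$ modulo $3$ if $3\mid m$, and to $1$ if $3\nmid m$ and $p\equiv2\bmod3$.

(ii) We exhibit ten sign changes of $\Psi(2\cos t)$ on $[0,\pi]$. If $A=C_{10}-2$, consider $t=j\pi/10$ for $0\le j\le10$. There $A$ takes the value $0$ for even $j$ and $-4$ for odd $j$, so by (\ref{small}) the signs alternate.

If $A=C_{10}-C_8$, then $p\ge13$ and $A(2\cos t)=-4\sin t\sin9t$. At $t=(2j+1)\pi/18$, for $0\le j\le8$, the value of $pA$ has sign $(-1)^{j+1}$ and absolute value at least $52\sin(\pi/18)>9$. Hence $\Psi$ has the same sign at these nine points. Moreover $\Psi$ is positive at $t=0$ and at $t=\pi$.

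(iii) The polynomial $\Psi$ is primitive and has prime leading coefficient. If it were reducible, it would have a monic factor in $\Z[Y]$ of positive degree, and hence a root $\theta$ which is an algebraic integer. By (ii) and (\ref{small}), all conjugates of the algebraic integer
$$-A(\theta)=\frac{2C_m(\theta)+5}{p}$$
would lie in the interval $(0,1)$. So would its norm, which is absurd.
\end{proof}

Let $y$ be a root of $\Psi$, and $\gamma$ a root of $x^2-yx+1$. By the proposition, $F=\Q(y)$ is totally real of degree $10$, and $E=\Q(\gamma)$ is a totally imaginary quadratic extension of $F$. We have $\gamma\bar\gamma=1$.

\begin{prop}\label{field}\textnormal{ }
\begin{enumerate}[(i)]
\item We have $(\gamma)=\fp\,\bar\fp^{-1}$ for a prime $\fp\ne\bar\fp$ of $E$ such that $E_\fp/\Q_p$ is totally ramified of degree $h$.
\item There is a place $v$ of $F$ with $F_v=\Q_3$ at which $y-2$ has valuation $2$.
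\item The extension $E/F$ is unramified at all finite places.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The element $\gamma$ is a root of the irreducible palindromic polynomial $f(x)=x^{10}\Psi(x+x^{-1})\in\Z[x]$, whose leading and constant coefficients are $p$. So $\gamma$ is a unit away from $p$. Furthermore
$$f(x)\equiv2x^{20-h}+5x^{10}+2x^h\mod p,$$
and the lowest nonzero term of the right hand side has degree $h$, also for $h=10$. The Newton polygon shows that $f$ has $h$ roots of valuation $1/h$ and $h$ roots of valuation $-1/h$ in $\bar\Q_p$, the others being units. The first $h$ roots are those of an Eisenstein polynomial. They define a single prime $\fp$, totally ramified of degree $h$, with uniformizer $\gamma$. The roots of negative valuation belong to $\bar\fp$.

(ii) By Proposition \ref{polynomial}(i), the class of $2$ is a simple root of $\Psi$ modulo $3$. By Hensel's lemma there is exactly one place $v\mid3$ of $F$ at which $y\equiv2$, and $F_v=\Q_3$. At this place $9=\Psi(2)$ is the product of $2-y$ and a unit.

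(iii) The prime $\mathfrak{q}=\fp\cap F$ has norm $p$ and splits in $E$. By (i), $y$ has valuation $-1$ at $\mathfrak{q}$ and is integral at all other places. Since $\Nm_{F/\Q}(\pm2-y)=\Psi(\pm2)/p$, the ideal $(y^2-4)\mathfrak{q}^2$ is integral of norm $\Psi(2)\Psi(-2)$, a power of $3$. The discriminant of $x^2-yx+1$ is $y^2-4$. Hence $E/F$ can only be ramified at places above $3$ where $y\equiv\pm2$.

The only place with $y\equiv2$ is $v$. There $y^2-4$ has valuation $2$, so adjoining its square root gives an unramified algebra. If $m$ is odd there is no place with $y\equiv-2$. If $m$ is even, the automorphism $y\mapsto-y$ of $F$ reduces this case to the previous one.
\end{proof}

\subsection{The transcendental lattice}

For $\lambda\in F^\times$ we equip the $\Q$-vector space $E$ with the form
$$\langle x,x'\rangle=\Tr_{E/\Q}(\lambda x\bar x').$$
If $\lambda$ is positive at exactly $r$ real places, the signature is $(2r,20-2r)$. The following is an adaptation of an argument of Gross and McMullen \cite{GM}.

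\begin{prop}\label{unimodular}
There are $\lambda\in F^\times$ and a fractional ideal $T_0\subset E$ such that $T_0$ is an even unimodular lattice of signature $(2,18)$.
\end{prop}

\begin{proof}
Let $\fD$ be the different of $F$. By Proposition \ref{field}(iii), $\fD\cO_E$ is the different of $E$. The dual lattice of a fractional ideal $\fa$ is therefore $(\lambda\bar\fa\fD)^{-1}$, and $\fa$ is unimodular if
\begin{equation}\label{normeq}
\lambda\,\fD\cdot\Nm_{E/F}(\fa)=\cO_F.
\end{equation}
In that case $\fa$ is also even, because $\langle x,x\rangle=2\Tr_{F/\Q}(\lambda x\bar x)$ and $\lambda x\bar x\in\fD^{-1}$ for $x\in\fa$.

By class field theory, $E/F$ corresponds to a quadratic character $\psi$ of the narrow class group of $F$, whose kernel consists of the classes of norms of ideals of $E$. All ten real places ramify in $E$, so $\psi((\lambda))=(-1)^{r}$. Consequently, if $(-1)^r=\psi(\fD)$, then (\ref{normeq}) has a solution after multiplying $\lambda$ by a totally positive element.

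We obtain even unimodular lattices for all $0\le r\le10$ of one fixed parity. The signature $4r-20$ of such a lattice is divisible by $8$. Thus this parity is odd, and $r=1$ occurs.
\end{proof}

A K3 surface with transcendental lattice $T_0$ has a hyperbolic plane as its N\'eron-Severi lattice, and is not a smooth quartic. We therefore pass to a sublattice of index three. Geometrically, this replaces an elliptic surface by a torsor of order three (cf.\ \cite{vG}).

Let $d\ge2$ be an integer prime to $3$, and let $S_d=\Z\xi\oplus\Z e$ be the lattice with
$$\xi^2=2d,\qquad\langle\xi,e\rangle=3,\qquad e^2=0.$$

\begin{prop}\label{sublattice}
There is a sublattice $T\subset T_0$ of index three such that
\begin{enumerate}[(i)]
\item $T$ is isometric to the orthogonal complement of a primitive copy of $S_d$ in the even unimodular lattice of signature $(3,19)$;
\item the id\`ele $\gamma^{(p)}$ of Section \ref{CMdescent} preserves $T\otimes\hat\Z$ and acts trivially on $A_T$.
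\end{enumerate}
\end{prop}

\begin{proof}
The lattice $T_0\otimes\Z_3$ is the orthogonal sum of its components at the places of $F$ above $3$. The component $T_v$ at the place of Proposition \ref{field}(ii) is unimodular of rank two. A nondegenerate binary form over $\F_3$ represents both nonzero classes, so there is $u_v\in T_v$ with $u_v^2\equiv2d\bmod3$. Choose $u\in T_0$ congruent to $u_v$ modulo $3$, and put
$$T=\{x\in T_0\mid\langle x,u\rangle\equiv0\bmod3\}.$$
We have $u\notin T$. Hence $T$ has index three, $T^\vee=T_0+\Z\frac u3$, and $A_T$ is cyclic of order $9$.

(i) Let $U$ be the hyperbolic plane, with isotropic basis $e,e'$ such that $\langle e,e'\rangle=1$. As $T_0$ is even, we can write $2d=u^2+6j$ with $j\in\Z$. In $T_0\oplus U$, the vectors $\xi=u+3e'+je$ and $e$ span a copy of $S_d$, which is primitive because $u\notin3T_0$. Its orthogonal complement is the image of the isometric embedding
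$$T\to T_0\oplus U,\qquad x\mapsto x-\tfrac13\langle x,u\rangle e.$$

(ii) The id\`ele $\gamma^{(p)}$ is a unit at every place, so it preserves $T_0\otimes\hat\Z$. It remains to look at the prime $3$, where it acts as $\gamma$. The element $(\gamma-1)/3$ has trace $(y-2)/3$ and norm $(2-y)/9$ over $F$, so it is integral above $v$. Thus $(\gamma-1)u_v\in3T_v$, and $\gamma$ preserves
$$T\otimes\Z_3=\{x\in T_0\otimes\Z_3\mid\langle x,u_v\rangle\in3\Z_3\}.$$
The group $A_T$ is generated by $u_v/3$. We have $(\gamma-1)u_v/3\in T_v$, and
$$\Big\langle\frac{(\gamma-1)u_v}3,u_v\Big\rangle=\frac{y-2}{6}\,u_v^2\in3\Z_3,$$
where $y$ is viewed in $F_v=\Q_3$. So $(\gamma-1)u_v/3$ lies in $T\otimes\Z_3$, and $\gamma$ acts trivially on $A_T$.
\end{proof}

\subsection{Existence over the prime field}

\begin{thm}\label{finiteheight}
Let $d\ge2$ be prime to $3$, let $p>2d+4$ be a prime, and let $1\le h\le10$. Then there is a K3 surface over $\F_p$ of height $h$, with geometric N\'eron-Severi lattice $S_d$, which carries a very ample line bundle of degree $2d$ defined over $\F_p$.
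\end{thm}

\begin{proof}
The assumptions imply $p\ge11$, so the preceding constructions apply. We first record two properties of $S_d$. The orthogonal complement of $\xi$ is generated by $3\xi-2de$, which has square $-18d$, so $\xi$ is orthogonal to no root. The isotropic vectors are the multiples of $e$ and of $3\xi-de$, whose products with $\xi$ are $3$ and $3d$. By Proposition \ref{saintdonat}, the class $\xi$ is therefore very ample as soon as it is ample, on any K3 surface of characteristic $0$ or $p$ with N\'eron-Severi lattice $S_d$.

Let $\varepsilon:E\to\C$ be an embedding above the real place at which $\lambda$ is positive, and let $\omega\in T\otimes\C$ span the line on which $E$ acts through $\varepsilon$. Then $\omega^2=0$ and $\langle\omega,\bar\omega\rangle>0$. The conjugates of this line under $\mathrm{Aut}(\C)$ span $T\otimes\C$, so no nonzero vector of $T$ is orthogonal to $\omega$. By Proposition \ref{sublattice}(i) and the surjectivity of the complex period map, there is a projective K3 surface $X$ with $\NS(X)=S_d$, $T(X)=T$ and period $\omega$.

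The endomorphism algebra of the Hodge structure $T_\Q$ is a field (cf.\ \cite{Huybrechts}, Chapter 3). It contains $E$, and $\dim_ET_\Q=1$, so $X$ has complex multiplication by $E$. Changing the identification $\NS(X)=S_d$ by reflections and a sign, we may assume that $\xi$ is ample, and hence very ample.

The discriminant of $S_d$ is $-9$. By Propositions \ref{field}(i) and \ref{sublattice}(ii), all assumptions of Proposition \ref{criterion} are satisfied. We obtain a K3 surface over $\F_p$ of height $[E_\fp:\Q_p]=h$ with geometric N\'eron-Severi lattice $S_d$, on which $\xi$ is ample and defined over $\F_p$. As we have seen, $\xi$ is then very ample.
\end{proof}

\begin{rem}
For $d=2$ the class $\xi-e$ is a root of degree one. The quartics of Theorem \ref{finiteheight} thus contain a line, which together with the plane section generates the geometric Picard group.
\end{rem}

\begin{cor}\label{allheights}
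For every prime $p$ and every $h\in\{1,\dots,10,\infty\}$ there is a smooth quartic surface in $\PP^3_{\F_p}$ of height $h$.
\end{cor}

\begin{proof}
For $p\le7$ see \cite{KS}, \cite{KTY} and \cite{BGP}. For $p\ge11$ and finite $h$, take $d=2$ in Theorem \ref{finiteheight}.

For $p\ge11$ and $h=\infty$ we use the classical quartics studied by Inose \cite{Inose}. Let $C$ be a supersingular elliptic curve over $\F_p$, and write it as $s^2=f(t,1)$ for a binary quartic form $f$ without repeated factors. The quartic
$$X:\ f(x_0,x_1)=f(x_2,x_3)$$
is smooth. The involution $(x_0:x_1:-x_2:-x_3)$ has eight isolated fixed points. Let $\tilde X$ be the blow-up of $X_k$ in these points, and $Y$ its quotient by the involution. With $t=x_0/x_1$, $t'=x_2/x_3$ and $z=(x_1/x_3)^2$, the function field of the smooth surface $Y$ is given by $z^2f(t,1)=f(t',1)$. So $Y$ is birational to the Kummer surface of $C\times C$, which has Picard number $22$.

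The group $H^2(W\cO)$ is a birational invariant of smooth projective surfaces, so $H^2(Y,W\cO)$ is not finitely generated over $W(k)$. As $p$ is odd, it is a direct summand of $H^2(\tilde X,W\cO)=H^2(X_k,W\cO)$. Hence $X$ has infinite height.
\end{proof}

\end{document}
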